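\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tdeg}{\deg_{\pm}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{The Threshold Degree of Almost All Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the smallest degree of a real polynomial that agrees in sign with a given Boolean function of $n$ variables. Wang and Williams, and Aspnes, Beigel, Furst and Rudich, conjectured that this degree is $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$ for almost all functions. The lower bound is classical, while the best earlier upper bound known to us is $n/2+O(\sqrt{n\log n})$. We prove the conjecture and find the exact exponent of the fraction of exceptions. The proof rests on a principle with a parallel in dense error correction: when the signs are random, transversality to a random coordinate subspace is enough to produce a dual certificate. We also determine the logarithm of the number of polynomial threshold functions, to first order, for every degree.
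\end{abstract}

\section{Introduction}

Polynomial threshold functions are a basic model in circuit complexity, learning theory and the study of neural networks \cite{MP,Saks,BV}. A real polynomial $W$ \emph{sign-represents} $f:\{0,1\}^n\to\{\pm1\}$ if $f(x)W(x)>0$ for all $x$. The least degree of such a polynomial is the \emph{threshold degree} $\tdeg f$. Parity requires degree $n$, but most functions require much less.

Counting dimensions suggests how much. Cover \cite{Cover} showed that a $K$-dimensional space of functions on $N$ points in general position begins to realize random labelings when $K$ passes $N/2$. For polynomials on the cube, this happens at degree $n/2$. Wang and Williams \cite{WW} and Aspnes, Beigel, Furst and Rudich \cite{ABFR} made the corresponding conjecture in the early 1990s:

\begin{quote}
{\em As $n\to\infty$, almost every Boolean function of $n$ variables has threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.}
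\end{quote}

The difficulty is that the cube is far from general position. The values of a polynomial of degree $d$ already obey a linear relation on the $2^{d+1}$ vertices of a subcube. Such relations only reduce the number of realizable labelings, so the lower bound in the conjecture survives, as shown by Anthony \cite{Anthony} and by Alon (see \cite{Saks}). For the upper bound, O'Donnell and Servedio \cite{OS} took $W$ to be the least-squares fit to $f$. They obtained degree $n/2+O(\sqrt{n\log n})$, at which the polynomials fill almost all of the $2^n$ dimensions instead of half.

Our approach has a parallel in the work of Ganesh, Wright, Li, Cand\`es and Ma \cite{GWLCM} on recovering a low-rank matrix from dense errors. There one needs a \emph{dual certificate}: a vector orthogonal to a given subspace $T$ that follows the signs of the errors on their support $\Omega$. Earlier arguments \cite{CLMW} required $T$ to be nearly orthogonal to the vectors supported on $\Omega$. The insight of \cite{GWLCM} is that, if the signs are random, any fixed positive angle between the two subspaces will do.

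A sign-representing polynomial is a certificate of this kind, with $T$ the orthogonal complement of the low-degree polynomials. In this paper we prove a similar principle that needs no angle at all and loses only a factor of two in probability. It turns the conjecture into a question about random erasures. We answer that question by splitting the erasures into independent batches, as in the golfing scheme \cite{Gross,CLMW,GWLCM}, and by using the symmetry of Reed--Muller codes.

\section{Assumptions and Main Result}

Write $X=\{0,1\}^n$ and $N=2^n$. Logarithms are natural unless a base is shown, and $\binom{n}{\le d}=\sum_{i\le d}\binom ni$.

\noindent{\bf Assumption A: Polynomial Model for $W$.} The certificate must lie in the space $V_d\subseteq\R^X$ of real polynomials of degree at most $d$. The dimension and the \emph{rate} of this space are
\[
K=\binom{n}{\le d},\qquad R_d=K/N.
\]

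\noindent{\bf Assumption B: Random Signs and Support for $E$.} We use the sign model of \cite{GWLCM}. The labels $E(x)$, $x\in X$, are independent, and
\begin{equation}\label{eq:signs}
\Pr(E(x)=1)=\Pr(E(x)=-1)=\rho/2,
\end{equation}
with $E(x)=0$ otherwise. We call $W$ a \emph{certificate} for $E$ if $E(x)W(x)>0$ whenever $E(x)\ne0$. Let $\tdeg E$ be the least $d$ for which $V_d$ contains a certificate. When $\rho=1$, this is the threshold degree of a uniformly random Boolean function.

\begin{thm}[\bf Threshold Degree of Random Signs]\label{thm:main}
Fix $\rho\in(0,1]$ and put $q=\rho/2$. There is a constant $C_1=C_1(\rho)$ such that the following hold for all large $n$.
\begin{enumerate}[(a)]
\item If $d\le 3n/4$ and
\begin{equation}\label{eq:gap}
R_d\ge q+\frac{C_1}{\sqrt{n\log n}},
\end{equation}
then
\[
q^{2^{d+1}}\le\Pr(\tdeg E>d)\le 8\,(2^{1/n}q)^{2^{d+1}}.
\]
\item If $R_d\le q-\epsilon$ with $\epsilon>0$, then
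\[
\Pr(\tdeg E\le d)\le e^{-2\epsilon^2N}.
\]
\end{enumerate}
\end{thm}

Thus the cube has the same capacity as points in general position. The margin in \eqref{eq:gap} is $o(n^{-1/2})$, which is less than the change in rate caused by a single degree near $n/2$. In particular,
\[
R_{\lceil n/2\rceil}-\tfrac12=\tfrac12-R_{\lfloor n/2\rfloor-1}\ge\frac1{2N}\binom{n}{\lfloor n/2\rfloor}\ge\frac1{3\sqrt n}
\]
for large $n$. Taking $\rho=1$ and these two degrees in Theorem~\ref{thm:main} proves the conjecture.

\begin{cor}\label{cor:main}
The fraction of Boolean functions of $n$ variables whose threshold degree is neither $\lfloor n/2\rfloor$ nor $\lceil n/2\rceil$ is
\[
2^{-(1+o(1))\,2^{\lceil n/2\rceil+1}}.
\]
For even $n$, almost every Boolean function has threshold degree exactly $n/2$.
\end{cor}

The method also counts the functions of each degree. Let $\mathcal N(n,d)$ be the number of Boolean functions with $\tdeg f\le d$.

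\begin{thm}[\bf Number of Threshold Functions]\label{thm:count}
As $n\to\infty$, uniformly over $1\le d\le n$,
\[
\log\mathcal N(n,d)=(1+o(1))\log\binom{N}{\le K}.
\]
\end{thm}

\noindent{\bf Relations to Existing Results.}
Corollary~\ref{cor:main} removes the whole term $O(\sqrt{n\log n})$ from the bound of \cite{OS}. Wang and Williams further predicted that the two values are equally likely when $n$ is odd. We do not prove this refinement; see Section~\ref{sec:disc}.

The problem of estimating $\mathcal N(n,d)$ is discussed in \cite{Saks}. Zuev \cite{Zuev} for $d=1$, and Baldi and Vershynin \cite{BV} for each fixed $d$, proved that
\begin{equation}\label{eq:BV}
\log_2\mathcal N(n,d)=(1+o(1))\,n^{d+1}/d!.
\end{equation}
The bounds of \cite{BV} remain asymptotically tight for $d=o(\log n)$. Theorem~\ref{thm:count} covers all degrees, and uses \eqref{eq:BV} only for $d\le2$.

Universality theorems for deterministic matrices with random signs, such as \cite{DSL}, do not apply here. They require off-diagonal entries of size $N^{-1/2+o(1)}$, whereas the projection onto $V_{\lceil n/2\rceil}$ has entries of order $(\log N)^{-1/2}$ between neighboring vertices.

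The closest work on erasures is the theorem of Kudekar et al.\ \cite{KKMPSU} that Reed--Muller codes achieve capacity. It concerns a fixed gap to capacity, and we need a gap below $n^{-1/2}$. We reach this gap by combining their argument, which uses the Bourgain--Kalai theorem \cite{BK}, with a count of low-weight codewords. Related passages from bit errors to block errors appear in \cite{KKMPU,AS,PSZ}.

\section{Main Ideas of the Proof}

We write $\Omega\sim\Ber(q)$ if each point belongs to $\Omega$ independently with probability $q$. Following \cite{GWLCM}, the same letter stands for the space of vectors supported in $\Omega$. For a subspace $T$, let
\[
\pi_T(q)=\Pr\big(\Omega\cap T\ne\{0\}\big),\qquad\Omega\sim\Ber(q).
\]
This is the probability that erasing the coordinates in $\Omega$ leaves an element of $T$ undetermined.

\begin{lemma}[\bf Dual Certificate]\label{lem:dual}
Let $X$ be any finite set, let $T\subseteq\R^X$ be any subspace, and let $E$ follow \eqref{eq:signs}. The probability that $T^\perp$ contains no certificate for $E$ lies between $\pi_T(\rho/2)$ and $2\pi_T(\rho/2)$.
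\end{lemma}

All four lemmas of this section are proved in the appendix. Lemma~\ref{lem:dual} differs from the construction in \cite{GWLCM} in two ways.
\begin{enumerate}
\item We impose no norm bound on the certificate. The angle condition of \cite{GWLCM} can therefore be weakened to $\Omega\cap T=\{0\}$.
\item The least-squares certificate of \cite{GWLCM} interpolates the signs, which needs transversality at density $\rho$. We only match the signs, and a random sign is correct by chance half of the time. Transversality at density $\rho/2$ suffices, so $\rho=1$ is allowed.
\end{enumerate}

Now take $X=\{0,1\}^n$ and $T=V_d^\perp$. Since the condition $\Omega\cap T=\{0\}$ is algebraic, we can verify it modulo two, where there is more symmetry. Identify $X$ with $\F_2^n$. Let $\varphi(x)\in\F_2^K$ list the values at $x$ of the multilinear monomials of degree at most $d$, and set
\[
\C=\Big\{v\in\F_2^X:\ \sum_x v(x)\varphi(x)=0\Big\}.
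\]
We use the following standard facts \cite[Ch.~13]{MS}. The space $\C$ is the Reed--Muller code of polynomials over $\F_2$ of degree at most $r=n-d-1$. It has dimension $N-K$ and is invariant under invertible affine maps of $\F_2^n$. Each nonzero word has \emph{weight} $|\supp\,v|\ge2^{d+1}$.

The space $T$ is defined by the same equations over $\R$. If $\Omega\cap T\ne\{0\}$, this intersection contains an integer vector whose entries have greatest common divisor one. Its reduction modulo two is a nonzero word of $\C$. Hence
\begin{equation}\label{eq:mod2}
\pi_T(q)\le\Pr\big(\exists\,v\in\C\setminus\{0\}:\ \supp\,v\subseteq\Omega\big).
\end{equation}

Put
\[
\gamma=\frac{C_1}{\sqrt{n\log n}},\qquad \ell=10\sqrt{n\log n}.
\]
Call a nonzero word \emph{heavy} if its weight exceeds $2^{-\ell/2}N$, and \emph{light} otherwise. We bound \eqref{eq:mod2} in two parts.

\begin{enumerate}
\item {\it Heavy words, by independent batches.} Write $\Omega=\Omega_1\cap\Omega_2$, where $\Omega_1\sim\Ber(p_0)$ and $\Omega_2\sim\Ber(q/p_0)$ are independent and $p_0=q+\gamma/3$. This is the golfing decomposition of $\Omega^c$ with two unequal batches. The first leaves a space of small dimension, and the second removes all of its heavy words.
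\item {\it Light words, by counting.} There are so few of these that a union bound applies.
\end{enumerate}

The first part needs a sharp threshold. The next lemma is a special case of a theorem of Bourgain and Kalai \cite{BK}. We include a short proof by the restriction method of \cite{BK,KKLMS}, since our argument depends on the factor $\log n$. Transitivity alone would give only the factor $n$, which is not enough.

\begin{lemma}\label{lem:sharp}
Fix $a\in(0,1/2)$. There is $c_1=c_1(a)>0$ such that the following holds for large $n$. Let $f$ be an increasing $\{0,1\}$-valued function of a subset of $\F_2^n\setminus\{0\}$, invariant under $GL_n(\F_2)$. Let $g(p)$ be its mean under $\Ber(p)$. Then for $a\le p\le1-a$,
\[
g'(p)\ge c_1\,n\log n\,\big(g(p)(1-g(p))-N^{-1/50}\big).
\]
\end{lemma}

\begin{lemma}\label{lem:heavy}
For a suitable $C_1(\rho)$, under the assumptions of Theorem~\ref{thm:main}(a), the probability that $\Omega\sim\Ber(q)$ contains the support of a heavy word is at most $\exp(-N^{0.9})$.
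\end{lemma}

The count of light words uses the derivative method of Kaufman, Lovett and Porat \cite{KLP}, as refined in \cite{ASW,SS}.

\begin{lemma}\label{lem:light}
Under the assumptions of Theorem~\ref{thm:main}(a), for each $w\le2^{-\ell/2}N$ the code $\C$ has at most $2^{w/n}$ words of weight $w$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) For large $n$ we have $2^{1/n}q\le2/3$, and also $2^{d+1}\le2N^{3/4}$. By \eqref{eq:mod2} and Lemmas~\ref{lem:heavy} and~\ref{lem:light},
\[
\pi_T(q)\le e^{-N^{0.9}}+\sum_{w\ge2^{d+1}}(2^{1/n}q)^w\le4\,(2^{1/n}q)^{2^{d+1}}.
\]
Conversely, fix a subcube of dimension $d+1$. The function equal to $(-1)^{x_1+\dots+x_n}$ on it and to zero elsewhere lies in $T$. Hence $\pi_T(q)\ge q^{2^{d+1}}$. Lemma~\ref{lem:dual} now gives both bounds.

(b) If $\Omega\cap T=\{0\}$, then $|\Omega|\le K$. By Lemma~\ref{lem:dual} and Hoeffding's inequality,
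\[
\Pr(\tdeg E\le d)\le\Pr(|\Omega|\le K)\le e^{-2\epsilon^2N}.\qedhere
\]
\end{proof}

\section{Examples}

Two cases that can be solved exactly show that both constants in Lemma~\ref{lem:dual} are best possible. A third example restates the main result as error correction.

\begin{enumerate}
\item {\it One relation.} Let $T$ be spanned by a vector $z$ with $s$ nonzero entries. Then $\pi_T(q)=q^s$. A certificate fails to exist exactly when $E$ agrees on $\supp\,z$ with the signs of $z$ or of $-z$. This has probability $2q^s$. For $d=n-1$ and $\rho=1$, we recover the fact that only parity and its negation need degree $n$.

\item {\it General position.} Let $T$ be generic of dimension $N/2$, and let $\rho=1$. By \cite{Cover}, a certificate exists with probability exactly $1/2$. Here $\pi_T(1/2)=\Pr(|\Omega|>N/2)$, which tends to $1/2$.

\item {\it Errors in every entry.} Let $\rho=1$, $L_0\in T$ and $D=L_0+E$. Consider the linear program (compare \cite{MR})
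\[
\min_{L\in T}\ \|D-L\|_\infty .
\]
A certificate $W\in T^\perp$ makes $L_0$ its unique solution. Indeed, if $Z\in T$ and $\|E-Z\|_\infty\le1$, then $E(x)Z(x)\ge0$ for all $x$, and $\langle W,Z\rangle=0$ forces $Z=0$. Multiplication by parity maps $V_d^\perp$ onto $V_{n-d-1}$ and preserves the law of $E$. So, with high probability, $\ell^\infty$ regression recovers every polynomial of degree below $\lfloor n/2\rfloor$ after a random $\pm1$ error is added to each of its values.
\end{enumerate}

\section{Discussion}\label{sec:disc}

We have shown that matching random signs is equivalent, up to a factor of two in failure probability, to correcting erasures of half the density. This holds for every subspace, and on the cube it determines the typical threshold degree.

The remaining question is how the functions divide between the two values when $n$ is odd. At $d=(n-1)/2$ the rate is exactly $1/2$, so Theorem~\ref{thm:main} does not apply. At most half of all functions have degree at most $d$ \cite{Anthony}. By Lemma~\ref{lem:dual}, an equal split would require $V_d$ to interpolate arbitrary data on a random set of $N/2-o(\sqrt N)$ points. Our erasure estimate is far from this precision.

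\section*{Appendix: Proofs of Lemmas \ref{lem:dual}--\ref{lem:light} and Theorem \ref{thm:count}}

{\bf \noindent Proof of Lemma \ref{lem:dual}.}
\begin{proof}
We use the deletion--restriction recursion for hyperplane arrangements \cite{Winder,Zas}. Let $V=T^\perp$ and $q=\rho/2$. Call $A\subseteq X$ \emph{independent} if the restriction map $V\to\R^A$ is onto. Equivalently, no nonzero vector of $T$ is supported in $A$. Let $\alpha(V)$ be the probability that $V$ contains no certificate. Let $\pi(V)=\pi_T(q)$ be the probability that $\Omega\sim\Ber(q)$ is not independent.

We prove $\pi\le\alpha\le2\pi$ by induction on $|X|$. Both quantities vanish when $X$ is empty. Otherwise fix $x\in X$. Let $V'$ and $V''$ be the restrictions to $X\setminus\{x\}$ of $V$ and of $\{W\in V:W(x)=0\}$, respectively.

\emph{Case 1: some $W\in V$ has $W(x)\ne0$.} Condition on the labels away from $x$. The vectors of $V$ that match these labels form a convex set $O$, open in $V$. There are three possibilities.
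\begin{itemize}
\item $O$ is empty. This has probability $\alpha(V')$, and there is no certificate.
\item $O$ meets $\{W(x)=0\}$. This has probability $1-\alpha(V'')$. As $O$ is open, $W(x)$ takes both signs on $O$, and a certificate exists.
\item Otherwise $W(x)$ has one strict sign on $O$, by convexity. There is no certificate exactly when $E(x)$ has the opposite sign, which has conditional probability $q$.
\end{itemize}
Therefore
\begin{equation}\label{eq:rec}
\alpha(V)=(1-q)\,\alpha(V')+q\,\alpha(V'').
\end{equation}
A set $A\not\ni x$ is independent for $V$ if and only if it is independent for $V'$. The set $A\cup\{x\}$ is independent for $V$ if and only if $A$ is independent for $V''$. So $\pi$ also obeys \eqref{eq:rec}, and both inequalities carry over.

\emph{Case 2: every $W\in V$ vanishes at $x$.} A certificate now requires $E(x)=0$, and independence requires $x\notin\Omega$. Hence
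\begin{align*}
\alpha(V)&=2q+(1-2q)\,\alpha(V'),\\
\pi(V)&=q+(1-q)\,\pi(V').
\end{align*}
The bound $\alpha(V')\le2\pi(V')$ gives $\alpha(V)\le2\pi(V)$. The bound $\alpha(V')\ge\pi(V')$ gives
\[
1-\alpha(V)=(1-2q)(1-\alpha(V'))\le1-\pi(V).\qedhere
\]
\end{proof}

{\bf \noindent Proof of Lemma \ref{lem:sharp}.}
\begin{proof}
Expand functions in the orthonormal product basis $(\chi_S)$ for $\Ber(p)$, and write
\[
\Inf_i(\psi)=\sum_{S\ni i}\hat\psi(S)^2,\qquad I(\psi)=\sum_i\Inf_i(\psi).
\]
We use two standard results \cite[Chs.~8 and 10]{OD}. The Margulis--Russo formula states that $I(f)=p(1-p)g'(p)$. Hypercontractivity gives $\beta=\beta(a)\ge2$ such that $\|G\|_4\le\beta^k\|G\|_2$ for all $G$ of degree at most $k$. By duality, the part of any function $F$ of degree at most $k$ has $2$-norm at most $\beta^k\|F\|_{4/3}$.

If $\psi$ is $\{0,1\}$-valued, its difference in coordinate $i$ takes values in $\{0,\pm1\}$. It is nonzero with probability $\Inf_i(\psi)/(p(1-p))$. Applying the dual bound to this difference, as in \cite{KKL}, and enlarging $\beta$, we get
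\begin{equation}\label{eq:kkl}
\sum_{S\ni i,\ |S|\le k}\hat\psi(S)^2\le\beta^{2k}\,\Inf_i(\psi)^{3/2}.
\end{equation}

We may assume $I(f)\le n^2$, as otherwise there is nothing to prove. Set
\[
t=\lfloor\tfrac12\log_2n\rfloor,\qquad \Delta=\Big\lfloor\frac{nt}{32\log_2\beta}\Big\rfloor .
\]
Then $\beta^\Delta\le N^{t/32}$ and $\Delta^t=N^{o(1)}$. It suffices to show that
\begin{equation}\label{eq:low}
\sum_{1\le|S|\le\Delta}\hat f(S)^2\le N^{-1/50},
\end{equation}
because then $g'\ge I(f)\ge\Delta\,(\Var f-N^{-1/50})$, and $\Var f=g(1-g)$. Each $S$ is a set of vectors in $\F_2^n$. We split \eqref{eq:low} according to the dimension of its span.

\emph{Dimension less than $t$.} Such sets have $|S|\le\sqrt n$. By transitivity, $\Inf_i(f)\le n^2/(N-1)$ for every $i$. By \eqref{eq:kkl}, these sets contribute at most
\[
\beta^{2\sqrt n}\sum_i\Inf_i(f)^{3/2}\le N^{-1/2+o(1)}.
\]

\emph{Dimension at least $t$.} Let $M$ be the contribution of these sets. Draw a set of coordinates $J\sim\Ber(1/\Delta)$. For each contributing $S$, the set $S\cap J$ consists of exactly $t$ linearly independent vectors with probability at least $\Delta^{-t}(1-1/\Delta)^\Delta\ge\Delta^{-t}/4$. We can therefore fix $J$ so that
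\begin{equation}\label{eq:M}
M\le4\Delta^t\sum_A\|G_A\|_2^2=4\Delta^t\sum_A\langle F_A,G_A\rangle .
\end{equation}
Here $A$ runs over the linearly independent $t$-subsets of $J$,
\[
F_A=\sum_{S:\,S\cap J=A}\hat f(S)\,\chi_{S\setminus A},
\]
and $G_A$ is the same sum restricted to $|S|\le\Delta$. Note that $\|G_A\|_2\le\|F_A\|_2$ and $\sum_A\|F_A\|_2^2\le1$.

The group $GL_n(\F_2)$ is transitive on linearly independent $t$-tuples. There are at least $N^t/2$ of them, and a set of size at most $\Delta$ contains at most $\Delta^t$. Averaging over the tuples gives
\begin{equation}\label{eq:orbit}
\|G_A\|_2^2\le\sum_{\substack{S\supseteq A\\|S|\le\Delta}}\hat f(S)^2\le2(\Delta/N)^t\le N^{-3t/4}.
\end{equation}

Put $\theta=N^{-t/4}$. Write $F_A=F_A'+F_A''$, where $F_A'$ keeps the values of $F_A$ of modulus greater than $\theta$. Then $\|F_A'\|_{4/3}\le\theta^{-1/2}\|F_A\|_2^{3/2}$. H\"older's inequality, hypercontractivity and \eqref{eq:orbit} yield
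\begin{align}
\sum_A\langle F_A',G_A\rangle
&\le\theta^{-1/2}\beta^\Delta\sum_A\|F_A\|_2^2\,\|G_A\|_2^{1/2}\notag\\
&\le N^{t/8+t/32-3t/16}=N^{-t/32}.\label{eq:big}
\end{align}

For $F_A''$, let $f_z$ be the function obtained by fixing the coordinates outside $J$ to $z$. Then $F_A(z)=\hat f_z(A)$ and $\Ex_z I(f_z)\le n^2$. Outside an event of probability at most $n^2N^{-1/20}$, we have $I(f_z)\le N^{1/20}$.

For such $z$, at most $N^{1/4}$ coordinates have $\Inf_i(f_z)>N^{-1/5}$. The sets $A$ made only of these coordinates contribute at most $N^{t/4}\theta^2=N^{-t/4}$ to $\sum_AF_A''(z)^2$. By \eqref{eq:kkl}, the other sets contribute at most $\beta^{2t}N^{-1/10}I(f_z)\le N^{-1/20+o(1)}$. For the exceptional $z$, the sum is at most one by Parseval's identity. Thus $\sum_A\|F_A''\|_2^2\le N^{-1/20+o(1)}$, and by Cauchy--Schwarz,
\[
\sum_A\langle F_A'',G_A\rangle\le N^{-1/40+o(1)}.
\]
Together with \eqref{eq:M} and \eqref{eq:big}, this gives $M\le N^{-1/40+o(1)}$, which proves \eqref{eq:low}.
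\end{proof}

{\bf \noindent Proof of Lemma \ref{lem:heavy}.}
\begin{proof}
For $A\subseteq X$, let $k(A)$ be the dimension of the space of words of $\C$ supported in $A$. For $A\subseteq X\setminus\{0\}$, put $f(A)=k(A\cup\{0\})-k(A)$. This is the indicator that $\varphi(0)$ lies in the span of $\varphi(A)$. It is increasing and $GL_n(\F_2)$-invariant. Let $g(p)$ be its mean.

By translation invariance, the derivative in $p$ of the mean of $k$ under $\Ber(p)$ is $Ng(p)$. Since $k(X)=N-K$, we obtain the area identity used in \cite{KKMPSU}:
\[
\int_0^1g(p)\,dp=1-R_d.
\]
Let $p_0=q+\gamma/3$ and $p_1=q+2\gamma/3$. As $g$ is increasing, $(1-p_1)g(p_1)\le1-R_d$. By \eqref{eq:gap}, this gives $1-g(p_1)\ge\gamma/3$.

\emph{First batch.} Take $c_1$ from Lemma~\ref{lem:sharp} with $a=\min(q,1/4)$, and set $C_1=60/c_1$. We claim that $g(p_0)\le2^{-\ell}$. If not, then throughout $[p_0,p_1]$,
\[
g(1-g)\ge2^{-\ell}\gamma/3\ge2N^{-1/50}.
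\]
By Lemma~\ref{lem:sharp}, the function $\log(g/(1-g))$ then grows on this interval by at least
\[
\frac{c_1}{2}\,n\log n\cdot\frac\gamma3=\ell.
\]
But it starts above $-\ell\log2$ and ends below $\log(3/\gamma)=O(\log n)$. This is a contradiction for large $n$.

It follows that $\Ex\,k(\Omega_1)=N\int_0^{p_0}g\le2^{-\ell}N$. Adding or removing one point changes $k$ by at most one. The bounded differences inequality gives
\[
\Pr\big(k(\Omega_1)>2^{1-\ell}N\big)\le\exp(-2\cdot4^{-\ell}N).
\]

\emph{Second batch.} Condition on $\Omega_1$ with $k(\Omega_1)\le2^{1-\ell}N$. Since $q/p_0\le1-\gamma/3$, a given heavy word is supported in $\Omega_2$ with probability at most $\exp(-\gamma2^{-\ell/2}N/3)$. Hence some heavy word is supported in $\Omega_1\cap\Omega_2$ with conditional probability at most
\[
\exp\big(2^{1-\ell}N-\gamma2^{-\ell/2}N/3\big)\le\exp(-2^{-\ell}N).
\]
As $2^\ell=N^{o(1)}$, the two failure probabilities sum to at most $\exp(-N^{0.9})$.
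\end{proof}

{\bf \noindent Proof of Lemma \ref{lem:light}.}
\begin{proof}
Since $R_d\ge q$, Hoeffding's inequality gives $d\ge n/2-O(\sqrt n)$. We may assume $w\ge2^{d+1}$, so that $w\ge2^{n/3}$. Choose the integer $j$ with
\[
N/8<2^jw\le N/4 .
\]
Then $\ell/2-3\le j\le r-2$.

Let $v\in\C$ have weight $w$. For a $j$-dimensional subspace $U\subseteq\F_2^n$, put
\[
v_U(x)=\sum_{u\in U}v(x+u)\in\F_2 .
\]
This is a $j$-fold discrete derivative of $v$, so it has degree at most $r-j$. It is constant on the cosets of $U$, so it is determined by its restriction to a complement of $U$. There are at most $2^{n^2}$ choices of $U$. All functions $v_U$ therefore belong to one family of size at most $2^{n^2+b}$, where $b=\binom{n-j}{\le r-j}$. For large $n$,
\[
\frac{n-j}2-(r-j)=\frac j2+d+1-\frac n2\ge2\sqrt{n\log n}.
\]
Hoeffding's inequality now gives $b\le2^{n-j}n^{-8}\le8wn^{-8}$.

Fix $x$ and choose $U$ uniformly. If $v_U(x)\ne v(x)$, then $x+U$ contains a point of $\supp\,v$ other than $x$. This has probability at most $w(2^j-1)/(N-1)\le1/4$. The majority of $8n+1$ independent copies of $v_U(x)$ thus differs from $v(x)$ with probability at most $e^{-n}<1/N$. For some choice of the subspaces, the majority equals $v$ at every $x$.

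So $v$ is determined by $8n+1$ members of the family. The base-two logarithm of the number of such words is at most
\[
(8n+1)(n^2+8wn^{-8})\le w/n.\qedhere
\]
\end{proof}

{\bf \noindent Proof of Theorem \ref{thm:count}.}
\begin{proof}
Order $X$ in any way. Call $A\subseteq X$ \emph{free} if $\{x\}\cup\{y\in A:y<x\}$ is independent for $V_d$ for every $x\in X$. Then
\begin{equation}\label{eq:nbc}
\mathcal N(n,d)=\#\{\text{free sets}\}.
\end{equation}
This is the broken-circuit form of Zaslavsky's theorem \cite{Zas}. To check it, run the induction of Lemma~\ref{lem:dual} with $\rho=1$ and with $x$ the first point. In Case~1, each side for $V$ is the sum of its values for $V'$ and $V''$. In Case~2 both sides vanish, and for empty $X$ both equal one.

Free sets are independent, so $\mathcal N(n,d)\le\binom N{\le K}$. For the lower bound, it suffices to treat sequences $d=d(n)$ along which $R_d$ has a limit $R$. By \eqref{eq:BV} we may assume $d\ge3$.

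\emph{Case $R>0$.} Fix $0<q<\min(R,1/2)$. Apply Theorem~\ref{thm:main}(a), with $\rho=2q$, to the least degree that satisfies \eqref{eq:gap}. That degree lies between $n/3$ and $\min(d,\lceil n/2\rceil)$. By Lemma~\ref{lem:dual} and monotonicity in the degree, $\pi_T(q)=o(1/N)$.

If $\Omega\sim\Ber(q)$ is not free, then $\Omega\cup\{x\}$ is dependent for some $x$. This has probability at most $N\pi_T(q)/q=o(1)$. So with probability $1-o(1)$, the set $\Omega$ is free and has size $(q+o(1))N$. Each set of that size has probability $2^{-(H(q)+o(1))N}$, where $H$ is the binary entropy. By \eqref{eq:nbc},
\[
\log_2\mathcal N(n,d)\ge(H(q)-o(1))N.
\]
Let $q$ increase to $\min(R,1/2)$. The claim follows because $\log_2\binom N{\le K}\le NH(\min(R_d,1/2))$.

\emph{Case $R=0$.} Here $\log\binom N{\le K}\le(1+o(1))K\log(N/K)$. Call a $K$-set $B\subseteq X$ a \emph{basis} if $\varphi(B)$ is a basis of $\F_2^K$. Translates of a basis are bases. Averaging over the translates shows that a $j$-dimensional subspace of $\F_2^K$ contains $\varphi(x)$ for at most $jN/K$ points $x$.

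Draw a basis point by point, each time uniformly among the points whose vectors lie outside the current span. After $j$ steps there are at least $N(K-j)/K$ choices. Hence each point has conditional probability at most $K/N$ at each step, and each unordered basis has probability at most $(K/N)^K$.

Call $B$ \emph{good} if, for every $x\notin B$, the expansion of $\varphi(x)$ in $\varphi(B)$ has more than $n^{3/2}$ terms. We claim that the random basis is good with probability $1-o(1)$. For $d\ge2\log_2n$ every basis is good, by the minimum weight of $\C$.

Suppose then that $3\le d<2\log_2n$, so that $\log K=O(\log^2n)$. Call a tuple of points \emph{balanced} if every polynomial over $\F_2$ of degree at most two sums to zero on it. Take $s\ge1$ independent uniform points. Put $n'=\lfloor n/2\rfloor$ and $u=\min(s,n')$. Let $Y_1,Y_2$ be the $s\times n'$ matrices formed by two disjoint groups of their coordinates.

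A balanced tuple has $Y_1^{\mathsf T}Y_2=0$. Given $Y_1$, this has probability $2^{-n'\rank Y_1}$. If $\rank Y_1<u/2$, then more than half of the first $u$ rows lie in the span of the rows before them, and each such span has at most $2^{n'/2}$ elements. This has probability at most $2^{u-n'u/4}$. So the tuple is balanced with probability at most
\[
2^{-n'u/2}+2^{u-n'u/4}\le2^{-nu/10}.
\]
The joint law of any $s$ points of the random basis is at most $K^s$ times the uniform law. The basis therefore has a nonempty balanced subset of size at most $n^{3/2}$ with probability at most
\[
\sum_{1\le s\le n^{3/2}}K^{2s}\,2^{-n\min(s,n')/10}=o(1).
\]

Assume there is no such subset. Suppose that $x\notin B$ and $\varphi(x)=\sum_{y\in A}\varphi(y)$, with $A\subseteq B$ and $|A|\le n^{3/2}$. The set $A$ is nonempty, and the evaluations of quadratics at its points are linearly independent. So some quadratic equals one at a chosen $y\in A$ and zero on the rest of $A$. Multiply it by an affine function that equals one at $y$ and zero at $x$. The product has degree at most $3\le d$ and sums to one on $A\cup\{x\}$, a contradiction. This proves the claim, and so there are at least $\frac12(N/K)^K$ good bases.

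Finally, let $m=\lceil K/\sqrt n\rceil$. A random $m$-subset of a good basis $B$ misses the expansion of a given $\varphi(x)$, $x\notin B$, with probability at most $(1-n^{3/2}/K)^m\le e^{-n}<1/N$. So some $m$-subset $Q\subseteq B$ meets all these expansions. By the pigeonhole principle, one set $Q$ serves at least $\frac12(N/K)^K/\binom Nm$ bases.

Order $X$ with $Q$ last. For each of these bases $B$ and each $x\in X$, the vector $\varphi(x)$ lies outside the span of $\{\varphi(y):y\in B,\ y<x\}$. Independence over $\F_2$ implies independence over $\R$, so $B$ is free. Since $m=o(K)$, we have $\log\binom Nm=o(K\log(N/K))$. Now \eqref{eq:nbc} gives
\[
\log\mathcal N(n,d)\ge(1-o(1))K\log(N/K).\qedhere
\]
\end{proof}

\end{document}
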